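\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{prb}{Problem}

\newcommand{\m}[1]{\mathbf{#1}}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\df@}{}
\DeclareMathOperator{\Cg}{Cg}
\DeclareMathOperator{\Sg}{Sg}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Taylor quasivarieties with the weak extension property]
{Finite bases for quasivarieties with a Taylor term and the weak extension property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quasivariety has the weak extension property if disjoint congruences of
its members always have disjoint relative closures. Dziobiak, Mar\'oti,
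McKenzie and Nurakunov showed that a finitely generated quasivariety of
finite signature with this property is finitely axiomatizable relative to
any finitely generated quasivariety containing it. We prove that, in the
presence of a Taylor term, it is finitely axiomatizable outright. The
variety it generates may be residually large. We also show that the weak
extension property is decidable for finitely generated quasivarieties with
a Taylor term. The main tool is Willard's difference algebra of an abelian
congruence in a variety with a weak difference term.
\end{abstract}

\maketitle

\section{Introduction}

Two lines of finite basis theorems descend from Baker's theorem
\cite{baker} on congruence distributive varieties. (All signatures in this
paper are finite.) The first concerns varieties with a finite residual
bound. Such a variety is finitely based if it is congruence modular
(McKenzie \cite{mckenzie}), if it is congruence meet-semidistributive
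(Willard \cite{willard2000}), or more generally if it has a difference term
(Kearnes, Szendrei and Willard \cite{ksw}). The second concerns finitely
generated quasivarieties. It begins with Pigozzi's theorem \cite{pigozzi}
on the relatively distributive case and continues in the work of Mar\'oti
and McKenzie \cite{mm}.

The two lines meet in the \emph{weak extension property} (WEP), which holds
in every variety and in every relatively modular quasivariety \cite{km}.
Dziobiak, Mar\'oti, McKenzie and Nurakunov \cite{dmmn} proved that a
finitely generated quasivariety $\K$ with the WEP is finitely axiomatizable
relative to any finitely generated quasivariety containing it. They removed
the relativization in two cases: when $\K$ is relatively
meet-semidistributive, and when $\K$ is relatively modular and lies in a
residually small congruence modular variety. In the first case they also
gave an algorithm to recognize the hypothesis. Their work leaves two
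questions. Does the WEP by itself give a finite basis? Can the WEP be
recognized from the generating algebras? Our goal is to answer both for
quasivarieties with a Taylor term.

\begin{thm}\label{thm:main}
Suppose $\F$ is a finite set of finite algebras of finite signature with a
common Taylor term, and $\K$ is the quasivariety generated by $\F$.
\begin{enumerate}
\item If $\K$ has the WEP, then $\K$ has a finite basis of quasi-identities.
\item There is an algorithm which, given $\F$, decides whether $\K$ has the
WEP, and if so produces such a basis.
\end{enumerate}
\end{thm}

When $\K$ is a variety, item (1) is the Taylor case of Park's conjecture,
so it contains the theorems of the first line. Our concern, however, is
with proper quasivarieties. A finite basis theorem for varieties with a
finite residual bound can be combined with \cite{dmmn} only when $\K$ lies
in such a variety. Theorem~\ref{thm:main} needs no such assumption, and the
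Appendix gives an example in which it fails. We do not treat quasivarieties
without a Taylor term.

The proof studies algebras $\m A$ whose $n$-generated subalgebras lie in
$\K$, for a large $n$. The chief difficulty is that a quotient of $\m A$
need not have the same property. What makes up for this is an idea from
Willard's recent paper \cite{willard}, which extends a construction of
Hagemann and Herrmann \cite{hh} and Freese \cite{freese} to varieties with
a weak difference term. In such varieties the classes of an abelian
congruence inside one class of its centralizer need not be isomorphic.
Willard showed that they nevertheless embed coherently in a single group,
which is part of the \emph{difference algebra} of the congruence. We
observe that equality of differences is expressed by one equation in four
elements. Centrality therefore passes from small subalgebras to $\m A$.
When the centralizer has small index, it also lets us replace a polynomial
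with arbitrarily many parameters by one with few.

Sections~\ref{sec:defs} and~\ref{sec:tools} collect definitions and tools.
In Section~\ref{sec:si} we use the difference algebra to analyze the
subdirectly irreducible members of $\K$. Section~\ref{sec:rad} reduces the
problem to algebras that are abelian extensions of members of $\K$. For
these we bound the index of the centralizer of a minimal abelian congruence
in Section~\ref{sec:cent}, and the index of a maximal congruence disjoint
from it in Section~\ref{sec:disj}. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:basis}. The strategy of transferring definable commutator
relations to a finitely based superclass comes from \cite{mckenzie,ksw},
and that of shortening polynomials by a pigeonhole argument comes from
\cite{baker,willard2000}.

\section{Definitions}\label{sec:defs}

Let $\K$ be a quasivariety. A congruence $\theta$ of an algebra $\m A$ is a
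\emph{$\K$-congruence} if $\m A/\theta\in\K$. We write $\theta'$ for the
least $\K$-congruence containing $\theta$. Two congruences are
\emph{disjoint} if their meet is $0$.

\begin{df}
An algebra $\m B\in\K$ has the \emph{WEP} if $\alpha\wedge\beta=0$ implies
$\alpha'\wedge\beta'=0$ for all congruences $\alpha,\beta$ of $\m B$. The
quasivariety $\K$ has the WEP if all of its members do.
\end{df}

We write $C(\alpha,\beta;\delta)$, and say that $\alpha$
\emph{centralizes $\beta$ modulo $\delta$}, if for every term $t$ and all
tuples $\m a\mathrel\beta\m b$ and $\m c\mathrel\alpha\m e$,
\[
t(\m a,\m c)\mathrel\delta t(\m b,\m c)\quad\text{implies}\quad
t(\m a,\m e)\mathrel\delta t(\m b,\m e).
\]
The largest such $\alpha$ is $(\delta:\beta)$. We omit ``modulo $0$.'' We
call $\beta$ \emph{abelian modulo $\delta$} if $C(\beta,\beta;\delta)$, and
write $[\beta,\beta]$ for the least such $\delta$. The elementary
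properties of this relation \cite[Theorem 2.19]{kk} are used without
comment. In particular, disjoint congruences centralize each other, and
$C(\alpha,\beta;\delta)$ depends on $\delta$ only through
$\beta\wedge\delta$. The restriction of a congruence to a subalgebra is
usually denoted by the same letter.

Polynomials $s(\m x,\m c)$ and $s(\m x,\m e)$, where $s$ is a term and
$\m c\mathrel\alpha\m e$, are \emph{$\alpha$-twins}. A polynomial is
\emph{over} a set if its parameters lie in that set. If $Q=(a,b)$ and $p$
is a unary polynomial, then $p(Q)=(p(a),p(b))$. The pair $Q$ is
\emph{trivial} if $a=b$.

A \emph{Taylor term} is an idempotent term satisfying a set of linear
identities that no projection satisfies. A \emph{weak near-unanimity term}
(WNU) is an idempotent term $w$ of arity at least $2$ for which
$w(x,\dots,x,y,x,\dots,x)$ does not depend on the position of $y$. A
\emph{weak difference term} for a variety is a term $d(x,y,z)$ satisfying
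$d(a,a,b)=b=d(b,a,a)$ whenever $(a,b)$ lies in an abelian congruence of a
member. A locally finite variety with a Taylor term has both a WNU and a
weak difference term; see \cite[Theorem 2.5]{willard} and the references
there.

\begin{df}
$\K_n$ is the class of algebras all of whose $n$-generated subalgebras lie
in $\K$. An algebra is \emph{small} if it lies in $\K$ and has at most
$|F_\K(n)|$ elements, where $\m F_\K(n)$ is the free algebra of rank $n$.
\end{df}

The following is in force from here to the end of Section~\ref{sec:disj}.

\begin{assum}\label{assum:main}
$\K$ is generated by a finite set $\F$ of algebras, not all trivial, each
with at most $m$ elements. The basic operations have arity at most $r$,
where $r\geq3$. The variety generated by $\K$ has a weak difference term
$d$ and a WNU $w$. Every \emph{small} algebra has the WEP.
\end{assum}

Any two distinct elements of a member of $\K$ are separated by a congruence
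of index at most $m$. That $d$ is a weak difference term is witnessed by
identities in two variables \cite[Appendix 2]{willard}. Hence $d$ is a weak
difference term, and $w$ is a WNU, for the variety $\mathcal W$ defined by
the two-variable identities of $\K$. Every algebra considered below lies in
$\mathcal W$.

We call a number \emph{bounded} if it is at most a quantity computable from
$\F$ alone, and so independent of $n$ and of the algebra under discussion.
A subalgebra is \emph{bounded} if it has a bounded number of generators. We
take $n$ larger than all the bounds that occur. Then bounded subalgebras of
members of $\K_n$ are small and have bounded size.

A statement about an arbitrary bounded subalgebra, or an arbitrary bounded
number of parameters, is a scheme. For each $k$, it holds for $k$
generators or parameters once $n$ exceeds a number computable from $k$ and
$\F$. Only finitely many instances are used, so there is a computable $n_0$
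such that all our arguments are valid for $n\geq n_0$. The proofs of
Proposition~\ref{prp:nonab} and Theorem~\ref{thm:disj} contain iterations
of unbounded length, but in both the bounds are the same in every round.

\section{Tools}\label{sec:tools}

We begin with the facts about abelian congruences that we need. They can
be found in \cite[Lemmas 3.1 and 3.5, Propositions 3.4, 3.12 and
3.15]{willard}, where their sources are given.

\begin{prp}\label{prp:ab}
Suppose $\m A\in\mathcal W$ and $\beta,\delta,\nu,\psi$ are congruences of
$\m A$.
\begin{enumerate}
\item If $\beta$ is abelian, then each $\beta$-class is an abelian group,
with any chosen element as zero, on which $d(x,y,z)=x-y+z$. Every
polynomial is affine on each product of $\beta$-classes.
\item If $\beta$ is abelian and $Q\in\beta$, then every pair in $\Cg(Q)$ is
$p(Q)$ for some unary polynomial $p$.
\item If $\beta$ is abelian modulo $\delta$, then
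$\beta\vee\delta=\delta\circ\beta\circ\delta$, the congruence
$(\beta\vee\delta)/\delta$ is abelian, and $\beta$ is abelian modulo every
congruence above $\delta$.
\item If $\psi\wedge\nu=0$ and $\psi\vee\nu$ covers $\psi$, then
$(\psi:\psi\vee\nu)=(0:\nu)$.
\end{enumerate}
\end{prp}

Let $\beta$ be abelian, and let $\m A(\beta)$ be $\beta$ regarded as a
subalgebra of $\m A^2$. The \emph{difference algebra} is
$D(\m A,\beta)=\m A(\beta)/\Delta$, where $\Delta$ is generated by the pairs
$((c,c),(e,e))$ with $(c,e)\in(0:\beta)$. We write $\langle a,b\rangle$ for
$(a,b)/\Delta$ and call it the \emph{difference} of $(a,b)$.

\begin{df}
Given congruences $\beta\leq\alpha$ and pairs $(a,b),(c,e)\in\beta$, write
\[
(a,b)\approx(c,e)\quad\text{if}\quad b\mathrel\alpha e\ \text{ and }\
d(a,b,e)=d(b,b,c).
\]
\end{df}

\begin{prp}\label{prp:diff}
Suppose $\m A\in\mathcal W$, $\beta\leq\alpha$, and $\alpha$ centralizes
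$\beta$.
\begin{enumerate}
\item The differences of the $\beta$-pairs in an $\alpha$-class $E$ lie in
an abelian group $G_E$. In it
$\langle a,b\rangle+\langle b,c\rangle=\langle a,c\rangle$, and
$\langle a,b\rangle=0$ if and only if $a=b$. Term operations of
$D(\m A,\beta)$ are group homomorphisms on products of these groups.
\item If $p_1,p_2$ are unary $\alpha$-twins and $Q\in\beta$, then $p_1(Q)$
and $p_2(Q)$ have the same difference.
\item Two $\beta$-pairs in one $\alpha$-class have the same difference if
and only if they are related by $\approx$.
\end{enumerate}
\end{prp}

\begin{proof}
(1) is contained in \cite[Theorem 4.6, Corollary 4.8, Lemmas 5.2 and
5.3]{willard}, together with Proposition~\ref{prp:ab}(1). (2) holds because
$\langle c,c\rangle=\langle e,e\rangle$ when $c\mathrel\alpha e$. For (3),
let the pairs be $(a,b)$ and $(c,e)$, and put $z=d(b,b,e)$. The polynomial
$d(x,b,e)$ is a twin of $d(x,b,b)$, so
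$\langle d(a,b,e),z\rangle=\langle a,b\rangle$. Similarly
$\langle d(b,b,c),z\rangle=\langle c,e\rangle$. Now apply (1).
\end{proof}

The next two lemmas are the means by which centrality passes from
subalgebras to the whole algebra.

\begin{lm}\label{lm:local}
Suppose $\m A\in\mathcal W$ and $\beta\leq\alpha$. If $\alpha$ centralizes
$\beta$ in every subalgebra generated by at most $4r$ elements, then
$\alpha$ centralizes $\beta$.
\end{lm}

\begin{proof}
In each such subalgebra, Proposition~\ref{prp:diff}(3) shows that $\approx$
is a congruence on the algebra of $\beta$-pairs, and that it never relates
a trivial pair to a nontrivial one. Hence in $\m A$ the relation $\approx$
is reflexive, is preserved by the basic operations, and never relates a
trivial pair to a nontrivial one. It relates $(c,c)$ to $(e,e)$ whenever
$c\mathrel\alpha e$. Therefore
\[
(t(\m a,\m c),t(\m b,\m c))\approx(t(\m a,\m e),t(\m b,\m e))
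\]
for all terms $t$ and all $\m a\mathrel\beta\m b$ and
$\m c\mathrel\alpha\m e$.
\end{proof}

\begin{df}
Suppose $\beta\leq\alpha$ and $\beta$ is abelian. We call $\beta$
\emph{$k$-coherent} if $p_1(Q)\approx p_2(Q)$ for all $Q\in\beta$ and all
unary $\alpha$-twins $p_1,p_2$ with at most $k$ parameters. We let
$\kappa(\beta)$ be the set of $Q\in\beta$ such that $Q\approx(e,e)$ for
some $e$.
\end{df}

\begin{lm}\label{lm:coh}
There is a bounded $k_0$ with the following property. Suppose $\m A$ is a
homomorphic image of a member of $\K_n$, and $\beta\leq\alpha$ with $\beta$
abelian and $k_0$-coherent. Then $\kappa(\beta)$ is a congruence. If
$\kappa(\beta)=0$, then $\alpha$ centralizes $\beta$.
\end{lm}

\begin{proof}
Let $(a,b)\in\beta$. Call a map $x\mapsto d(x,c,e)$ a \emph{shift} if $c$
and $e$ lie in the $\alpha$-class of $b$. By definition, each pair in
$\kappa(\beta)$ is collapsed by a shift. Conversely, suppose a composite
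$g$ of at most two shifts collapses $(a,b)$, and let $p$ be a unary
polynomial with at most $r$ parameters. Replacing the parameters of $g$ by
$b$ gives a twin of $g$ which fixes $a$ and $b$. So coherence gives
$(p(a),p(b))\approx(pg(a),pg(b))$, whence $(p(a),p(b))\in\kappa(\beta)$.

It follows that $\kappa(\beta)$ is symmetric and is closed under basic
translations and shifts. If $(a,b),(b,c)\in\kappa(\beta)$, choose a shift
$g_1$ collapsing $(a,b)$ and a shift $g_2$ collapsing $(g_1(b),g_1(c))$.
Then $g_2g_1$ collapses $(a,c)$. Thus $\kappa(\beta)$ is a congruence.

Now assume $\kappa(\beta)=0$. By Lemma~\ref{lm:local} it suffices to check
the term condition for tuples $\m a\mathrel\beta\m b$ and
$\m c\mathrel\alpha\m e$ from a $4r$-generated subalgebra. After
identifying variables, these tuples have bounded length; this determines
$k_0$. Put
\[
u=t(\m a,\m c),\quad v=t(\m b,\m c),\quad
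u^*=t(\m a,\m e),\quad v^*=t(\m b,\m e).
\]
Let $u_i$ and $u_i^*$ be obtained from $v$ and $v^*$ by changing only $b_i$
to $a_i$. Coherence gives $d(u_i,v,v^*)=d(v,v,u_i^*)$ for each $i$. Take
$v$, $v^*$ and $d(v,v,v^*)$ as the zeros of their $\beta$-classes. Then
$u=\sum u_i$ and $u^*=\sum u_i^*$, and the maps $d(x,v,v^*)$ and $d(v,v,x)$
are additive. Hence $(u,v)\approx(u^*,v^*)$. If $u^*=v^*$, then
$(u,v)\in\kappa(\beta)$, so $u=v$.
\end{proof}

The next lemma is a form of the restrictions on pentagons in Taylor
varieties found by Kearnes and Kiss \cite[Chapter 4]{kk}. A WNU gives a
short proof.

\begin{lm}\label{lm:pent}
Suppose $\m A\in\mathcal W$, $\alpha$ centralizes $\mu$, and
$\delta,\pi\leq\alpha$. If $\delta\wedge\mu=0$ and
$\pi\wedge(\delta\vee\mu)\leq\delta$, then $(\delta\vee\pi)\wedge\mu=0$.
\end{lm}

\begin{proof}
Otherwise choose a nontrivial $(a,b)\in\mu\cap(\delta\circ\pi)^l$ with $l$
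minimal. If $l=1$, say $a\mathrel\delta x\mathrel\pi b$, then
$(x,b)\in\pi\wedge(\delta\vee\mu)\leq\delta$. This puts $(a,b)$ in
$\delta\wedge\mu$, which is impossible. So the chain from $a$ to $b$ begins
$a\mathrel\delta x\mathrel\pi e\mathrel\delta y\mathrel\pi z$. Let
$f(v)=w(v,e,\dots,e)$. Then
\[
f(a)\mathrel\delta w(x,e,\dots,e)=w(e,x,e,\dots,e)\mathrel\delta
w(y,x,e,\dots,e)\mathrel\pi f(y)\mathrel\pi f(z).
\]
Thus $(f(a),f(b))\in\mu\cap(\delta\circ\pi)^{l-1}$, and so $f(a)=f(b)$.

By the WNU identities, changing $a$ to $b$ in any one place of $w$ has no
effect when the other arguments equal $e$. Since $\alpha$ centralizes
$\mu$, the same holds when the other arguments come from $\{a,b\}$. Hence
$a=w(a,\dots,a)=w(b,\dots,b)=b$, a contradiction.
\end{proof}

Finally we record how the WEP is used. Item (2) is essentially the argument
behind the relative finite basis theorem of \cite{dmmn}.

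\begin{lm}\label{lm:wep}\leavevmode
\begin{enumerate}
\item Suppose $\m B$ is small, $\nu$ is a minimal congruence of $\m B$, and
$\psi$ is maximal among the congruences disjoint from $\nu$. Then
$\m B/\psi$ is a subdirectly irreducible member of $\K$ with at most $m$
elements. Its monolith is $(\psi\vee\nu)/\psi$, and
$(\psi:\psi\vee\nu)=(0:\nu)$.
\item Suppose $\m A\in\K_n$, $\gamma$ is a congruence of bounded index, and
$P$ is a nontrivial pair. Let $\m C$ be generated by the entries of $P$ and
a transversal for $\gamma$. If $\gamma\wedge\Cg^{\m C}(P)=0$ in $\m C$,
then $P\notin\gamma'$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) The WEP gives $\psi'\wedge\nu=0$, so $\psi'=\psi$. Every congruence
properly above $\psi$ contains $\nu$. A subdirectly irreducible member of
$\K$ embeds in a member of $\F$. The last claim is
Proposition~\ref{prp:ab}(4).

(2) By the WEP for $\m C$, some $\K$-congruence of $\m C$ contains
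$\gamma|_C$ and omits $P$. Since $\m C/\gamma\cong\m A/\gamma$, it induces
a $\K$-congruence of $\m A$ which contains $\gamma$ and omits $P$.
\end{proof}

\section{The subdirectly irreducible members}\label{sec:si}

In a residually small congruence modular variety, the centralizer of the
monolith of a subdirectly irreducible algebra is abelian
\cite[Chapter 10]{fm}. The proof builds large quotients of fibre powers.
The difference algebra lets us carry out this construction here, and the
WEP keeps the quotients in $\K$.

\begin{thm}\label{thm:si}
Suppose $\m S\in\K$ is subdirectly irreducible with monolith $\mu$, and
$\alpha=(0:\mu)$. Then $\alpha$ is an abelian $\K$-congruence.
\end{thm}

\begin{proof}
If $\mu$ is nonabelian then $\alpha=0$, so assume $\mu$ is abelian.

In $\m S(\mu)$, the congruence $\Delta$ is disjoint from the kernel of the
first projection, by Proposition~\ref{prp:diff}(1). By the WEP, so is
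$\Delta'$. The relation
\[
\alpha^*=\{(x,y):(x,x)\mathrel{\Delta'}(y,y)\}
\]
is a $\K$-congruence of $\m S$ containing $\alpha$. If
$(x,x)\mathrel{\Delta'}(y,z)$ and $x\mathrel{\alpha^*}y$, then
$(y,y)\mathrel{\Delta'}(y,z)$, so $y=z$. Therefore $\alpha^*$ centralizes
$\mu$, and $\alpha=\alpha^*$ is a $\K$-congruence.

Put $k=m^{m^2}+1$. Let $\m B\leq\m S^k$ consist of the tuples whose entries
lie in a single $\alpha$-class; this algebra is small. Let $\bar\alpha$ and
$M$ be the congruences of $\m B$ given coordinatewise by $\alpha$ and
$\mu$. Then $\bar\alpha$ centralizes $M$. Let $\eta_i$ relate the tuples
that agree outside coordinate $i$, and put $M_i=M\wedge\eta_i$. For
$(\m x,\m y)\in M$ define
\[
s(\m x,\m y)=\sum_{i=1}^k\langle x_i,y_i\rangle .
\]
By Proposition~\ref{prp:diff}(1), the pairs in $M$ with $s=0$ form a
congruence $\xi$, which is disjoint from each $M_i$. Choose a minimal
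congruence $\nu\leq M_1$, and choose $\lambda\geq\xi$ maximal among the
congruences disjoint from $\nu$. By Lemma~\ref{lm:wep}(1), $\lambda$ has
index at most $m$.

\medskip\noindent\textsc{Claim.} $\lambda\wedge\eta_i=0$ for each $i$.

\medskip
First suppose that $(\m x,\m y)\in\lambda\wedge M_i$ is nontrivial, and fix
a nontrivial $(\m a,\m b)\in\nu$. Using Proposition~\ref{prp:ab}(2), apply
a polynomial of $\m S$ coordinatewise to arrange that
$(x_i,y_i)=(a_1,b_1)$. Put $\m z=d(\m b,\m b,\m y)$. By
Proposition~\ref{prp:diff}(2),
\[
s(d(\m a,\m b,\m y),\m z)=\langle a_1,b_1\rangle=s(d(\m b,\m b,\m x),\m z).
\]
Hence $d(\m a,\m b,\m y)\mathrel\xi d(\m b,\m b,\m x)\mathrel\lambda\m z$.
So $(d(\m a,\m b,\m y),\m z)$ is a nontrivial pair in $\lambda\wedge\nu$,
which is impossible. Thus $\lambda\wedge M_i=0$.

Now let $\delta=\lambda\wedge\eta_i$, and let $\pi$ be the kernel of the
$i$th projection. Then $\pi\wedge(\delta\vee M_i)\leq\pi\wedge\eta_i=0$, so
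Lemma~\ref{lm:pent} gives $(\delta\vee\pi)\wedge M_i=0$. If $\delta\neq0$,
then $\delta\vee\pi>\pi$. As $\m B/\pi\cong\m S$, this would force
$\delta\vee\pi\geq M_i\neq0$. The Claim follows.

\medskip
For $x\mathrel\alpha e$, let $e[x]_i$ be the tuple with $x$ in coordinate
$i$ and $e$ elsewhere. By the choice of $k$, there are $i\neq j$ such that
$e[x]_i\mathrel\lambda e[x]_j$ for all $(x,e)\in\alpha$. Suppose
$c\mathrel\alpha e$, $\m a\mathrel\alpha\m b$, and
$t(\m a,c)=t(\m b,c)=u$. Apply $t$ to the tuples $a_l[b_l]_j$, with last
argument first $c[e]_i$ and then $c[e]_j$. This gives
\[
u[t(\m a,e)]_i\mathrel\lambda u[t(\m b,e)]_j\mathrel\lambda u[t(\m b,e)]_i.
\]
By the Claim, $t(\m a,e)=t(\m b,e)$. The term condition can be checked one
parameter at a time, so $\alpha$ is abelian.
\end{proof}

Combining this with Lemma~\ref{lm:wep}(1) gives the following.

\begin{cor}\label{cor:si}
Suppose $\m B$ is small, $\nu$ is a minimal congruence, and $\psi$ is
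maximal among the congruences disjoint from $\nu$. Then $(0:\nu)$ is a
$\K$-congruence of index at most $m$, and it is abelian modulo $\psi$. If
$\nu$ is nonabelian, then $(0:\nu)=\psi$.
\end{cor}

\section{The abelian radical}\label{sec:rad}

For small $\m B$, let $\rad(\m B)$ be the intersection of the congruences
$(0:\nu)$ as $\nu$ ranges over the minimal congruences of $\m B$.

\begin{lm}\label{lm:rad}
Suppose $\m B$ is small. Then $\rad(\m B)$ is a $\K$-congruence and is the
largest abelian congruence of $\m B$. If $Q\notin\rad(\m B)$, then $Q$
generates a nonabelian congruence in some subalgebra generated by its
entries and at most $m$ further elements.
\end{lm}

\begin{proof}
By Corollary~\ref{cor:si}, $\rho=\rad(\m B)$ is a $\K$-congruence. Suppose
$[\rho,\rho]$ contains a minimal congruence $\nu$, and take $\psi$ as in
that corollary. Then $[\rho,\rho]\leq\psi$, which is absurd. So $\rho$ is
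abelian. An abelian congruence either contains a given minimal congruence
or is disjoint from it, and so centralizes it in either case.

If $Q\notin(0:\nu)$, then by Lemma~\ref{lm:wep}(1) the image of $Q$ in
$\m B/\psi$ generates a congruence which contains the monolith and does not
centralize it. This congruence is nonabelian. By
Proposition~\ref{prp:ab}(3), so is the congruence generated by $Q$ in any
subalgebra that contains $Q$ and a transversal for $\psi$.
\end{proof}

\begin{df}
For $\m A\in\K_n$, let $\sigma(\m A)$ be the set of pairs $Q$ that generate
an abelian congruence in every subalgebra generated by the entries of $Q$
and at most $m$ further elements.
\end{df}

\begin{prp}\label{prp:sigma}
Suppose $\m A\in\K_n$. Then $\sigma=\sigma(\m A)$ is an abelian congruence,
and $\m A/\sigma\in\K_{n-m}$.
\end{prp}

\begin{proof}
By Lemma~\ref{lm:rad}, $\sigma\cap B^2\subseteq\rad(\m B)$ for every small
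$\m B\leq\m A$. Let $\m B$ have at most $n-m$ generators, and let $R$ lie
in the $\K$-congruence of $\m B$ generated by $\sigma\cap B^2$. If $\m B_1$
is generated by $B$ and $m$ further elements, then $R\in\rad(\m B_1)$.
Hence $R\in\sigma$. So $\sigma$ restricts to a $\K$-congruence on each such
$\m B$. It follows that $\sigma$ is a congruence and that
$\m A/\sigma\in\K_{n-m}$. It is abelian by Lemma~\ref{lm:local}.
\end{proof}

\begin{prp}\label{prp:series}
Suppose $\m A\in\K_n$ with $n\geq n_0+m^2$. Put $\m A_0=\m A$ and
$\m A_{j+1}=\m A_j/\sigma(\m A_j)$. Then $\sigma(\m A_j)=0$ for some
$j\leq m$.
\end{prp}

\begin{proof}
Write $\m A_j=\m A/\sigma_j$, and suppose that
$0=\sigma_0<\sigma_1<\dots<\sigma_{m+1}$. Choose
$Q_{m+1}\in\sigma_{m+1}\setminus\sigma_m$. Given
$Q_j\in\sigma_j\setminus\sigma_{j-1}$ with $j\geq2$, there is a subalgebra
on at most $m+2$ generators in which $\beta=\Cg(Q_j)$ is not abelian modulo
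$\sigma_{j-2}$. Choose $Q_{j-1}\in[\beta,\beta]\setminus\sigma_{j-2}$. This
pair lies in $\sigma_{j-1}$, because $\sigma_j/\sigma_{j-1}$ is abelian.

These subalgebras together generate a bounded subalgebra $\m C$. Let $\psi$
be a congruence of $\m C$ of index at most $m$ which omits $Q_1$. Let $i_j$
be least with $Q_j\in\psi\vee\sigma_{i_j}$ in $\m C$. Each $Q_j$ generates
$Q_1$, so $i_j\geq1$. By Proposition~\ref{prp:ab}(3), $\Cg(Q_j)$ is abelian
modulo $\psi\vee\sigma_{i_j-1}$, so $i_{j-1}<i_j$. We obtain a chain of
$m+1$ distinct congruences above $\psi$, which is impossible.
\end{proof}

Away from the radical we can argue much as in the meet-semidistributive
case \cite{willard2000,mm}, once we have found a nonabelian minimal
congruence to work with.

\begin{prp}\label{prp:nonab}
Suppose $\m A\in\K_n$ is finitely generated, and $\beta$ is a nonzero
congruence disjoint from $\sigma(\m A)$. Then there is a $\K$-congruence
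which does not contain $\beta$ but contains every congruence disjoint from
$\beta$.
\end{prp}

\begin{proof}
For $P\in\beta$, let $P^\perp$ be the set of pairs $R$ such that $\Cg(P)$
and $\Cg(R)$ are disjoint in every subalgebra generated by the entries of
$P$ and $R$ and at most $m+2$ further elements.

\medskip\noindent\textsc{Claim.} If $\m C$ is a bounded subalgebra
containing $P$, and $X\subseteq P^\perp\cap C^2$, then
$\Cg^{\m C}(X)\wedge\Cg^{\m C}(P)=0$.

\medskip
Suppose this meet contains a minimal congruence $\nu$. We first arrange
that $\nu$ is nonabelian. If it is abelian, take a nontrivial $Q\in\nu$. As
$Q\notin\sigma(\m A)$, we can adjoin $m$ elements to $\m C$ to get $\m C_1$
with $Q\notin\rad(\m C_1)$. Choose a minimal congruence $\nu_1$ of $\m C_1$
with $Q\notin(0:\nu_1)$. Then $\nu_1\leq\Cg^{\m C_1}(Q)$. The restriction
of $(0:\nu_1)$ to $\m C$ is disjoint from $\nu$, so it is properly
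contained in $(0:\nu)$. Thus replacing $(\m C,\nu)$ by $(\m C_1,\nu_1)$
increases the index of the centralizer. By Corollary~\ref{cor:si}, after at
most $m$ replacements $\nu$ is nonabelian.

Now $\psi=(0:\nu)$ omits $P$ and some $R\in X$, and $\m C/\psi$ is
subdirectly irreducible with nonabelian monolith. Let $\m D$ be generated
by $P$, $R$, a transversal for $\psi$, and a nontrivial pair in $\nu$. Let
$\nu_0\leq\nu$ be a minimal congruence of $\m D$. Its image in
$\m D/\psi=\m C/\psi$ generates the monolith, so $\nu_0$ is nonabelian by
Proposition~\ref{prp:ab}(3). If $\Cg^{\m D}(P)$ were disjoint from $\nu_0$,
then $\psi\vee\Cg^{\m D}(P)$ would both centralize and contain $\nu_0$. So
$\nu_0\leq\Cg^{\m D}(P)$, and likewise $\nu_0\leq\Cg^{\m D}(R)$. This
contradicts $R\in P^\perp$ and proves the Claim.

\medskip
Enlarging $\m C$ by the elements that would witness a failure, we deduce
two things from the Claim. First, $P^\perp$ is a congruence. Second,
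$P^\perp\subseteq P_1^\perp$ whenever $P_1\in\Cg^{\m C}(P)$ with $\m C$
bounded.

Let $P\in\beta$ be nontrivial and let $x_0,\dots,x_m\in A$. List the pairs
$(x_i,x_j)$ with $i<j$ as $R_1,\dots,R_s$, and put $P_0=P$. As long as
$R_l\notin P_{l-1}^\perp$, adjoin $m+2$ more elements and choose a
nontrivial $P_l\in\Cg(P_{l-1})\wedge\Cg(R_l)$. We cannot reach $P_s$,
because a congruence of index at most $m$ omitting $P_s$ would omit every
$R_l$. So there is a nontrivial $P^*\in\beta$ such that $(P^*)^\perp$
contains $P^\perp$ and some $(x_i,x_j)$.

As $A$ is countable, we can repeat this for every $(m+1)$-tuple. We get an
increasing chain of congruences of the form $P^\perp$ whose union has index
at most $m$. A congruence of finite index on a finitely generated algebra
of finite signature is finitely generated. Hence $P^\perp$ has index at
most $m$ for some nontrivial $P\in\beta$. By the Claim and
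Lemma~\ref{lm:wep}(2), $P\notin(P^\perp)'$. Every congruence disjoint from
$\beta$ is contained in $P^\perp$.
\end{proof}

\section{The centralizer of a minimal abelian congruence}\label{sec:cent}

Throughout this section, $\m A\in\K_n$ and $\sigma$ is an abelian
congruence of finite index. The following notions are relative to a
congruence $\alpha\geq\sigma$ of index at most $m$.

\begin{df}
A \emph{test} is a binary polynomial $t$ together with an $\alpha$-class
$E$. It applies to the pairs $(a,b)\in\sigma\cap E^2$, and its
\emph{output} on $(a,b)$ is $(t(a,b),t(b,b))$. The test \emph{sees} a pair
if it applies to it with nontrivial output. It sees the pair \emph{modulo}
a congruence $\zeta$ if the output is not in $\zeta$. It sees a congruence
(modulo $\zeta$) if it sees one of its pairs (modulo $\zeta$).
\end{df}

The output on $Q$ lies in $\Cg(Q)$. Unary polynomials may be regarded as
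tests. Tests whose classes match can be composed: $t_1$ followed by $t_2$
is $t_2(t_1(x,y),t_1(y,y))$. On a $\sigma$-class, $t(a,b)-t(b,b)$ is an
additive function of $a-b$, by Proposition~\ref{prp:ab}(1). So the pairs in
that class which a test does not see (modulo $\zeta$) form an equivalence
relation.

Given unary $\alpha$-twins $p_1,p_2$, their \emph{twin test}, on any class,
is
\begin{multline*}
q(x,y)=d\bigl(d(p_1(x),p_1(y),p_2(y)),\\
d(p_1(y),p_1(y),p_2(x)),\ d(p_1(y),p_1(y),p_2(y))\bigr).
\end{multline*}
On $Q\in\sigma$, the three inner values lie in one $\sigma$-class. Hence
the output lies in a congruence $\delta$ exactly when
$p_1(Q)\approx p_2(Q)$ holds modulo $\delta$. If $p_1=p_2$, the output is
always trivial.

\begin{lm}\label{lm:conn}
Suppose $Q\in\sigma$, and a test with a bounded number of parameters sees
$\Cg(Q)$. Then it sees $p(Q)$ for some unary polynomial $p$ with at most
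$m^2$ parameters.
\end{lm}

\begin{proof}
Let $Z$ be the set of $Q\in\sigma$ for which there is no such $p$. It is an
equivalence relation, and it contains no pair seen by the test. It suffices
to show that $Z$ is closed under basic translations.

Suppose the test sees $p(Q)$, where $p$ has at most $m^2+r$ parameters. In
the bounded subalgebra generated by $Q$ and all the parameters involved,
choose a congruence $\psi$ of index at most $m$ omitting the output.
Replace the parameters of $p$ by representatives of their
$(\psi\wedge\alpha)$-classes. This gives a polynomial $p_0$ with at most
$m^2$ parameters, and the test sees $p_0(Q)$.
\end{proof}

\begin{df}
Let $\zeta,\beta\leq\sigma$. We call $\beta$ \emph{homogeneous over
$\zeta$} if $\beta\nleq\zeta$, and every test with at most $n-2$ parameters
which sees $\beta$ also sees each $\beta_1\leq\beta$ with
$\beta_1\nleq\zeta$.
\end{df}

Since $\sigma$ is abelian, the set of pairs seen by a test depends only on
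the $\sigma$-classes of its parameters. As $\sigma$ has finite index, the
tests with at most $n-2$ parameters see only finitely many different sets
of pairs. Therefore every $\beta_0\leq\sigma$ with $\beta_0\nleq\zeta$
contains a congruence that is homogeneous over $\zeta$.

\begin{thm}\label{thm:cent}
Every nonzero congruence $\beta_0\leq\sigma$ contains a minimal congruence
$\mu$ such that $(0:\mu)$ has index at most $m$.
\end{thm}

\begin{proof}
At first we use tests relative to the total congruence, so a test is just a
binary polynomial. Choose $\beta\leq\beta_0$ homogeneous over $0$. Call a
test \emph{live} if it sees $\beta$. Passing to a nonzero congruence below
$\beta$ does not change which tests are live.

\medskip\noindent\textsc{Claim 1.} Each bounded subalgebra $\m C$ has a
congruence $\gamma$ of index at most $m$ such that $\gamma$-twin tests over
$C$ are both live or both not live.

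\medskip
There are boundedly many live tests over $C$. Starting from a nontrivial
pair in $\beta$, apply them one after another. Homogeneity and
Lemma~\ref{lm:conn} let us insert a polynomial with at most $m^2$
parameters before each test so that every output is nontrivial. All of this
takes place in a bounded subalgebra containing $C$. There, choose a
congruence $\gamma$ of index at most $m$ omitting the last output. Then
$\gamma$ omits every output. A $\gamma$-twin of a live test, applied to the
same input, also has output outside $\gamma$, and so is live. This proves
Claim~1.

\medskip
Define $a\mathrel\alpha b$ to mean that, for every term $s$ and every
$m$-tuple $\m c$, the tests $s(x,y,a,\m c)$ and $s(x,y,b,\m c)$ are both
live or both not live. This is an equivalence relation containing $\sigma$.
The defining condition extends to tuples $\m c$ of any bounded length,
since Claim~1 lets us replace $\m c$ by a tuple with at most $m$ distinct
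entries. So $\alpha$ is closed under basic translations and is a
congruence. Its index is at most $m$: otherwise apply Claim~1 to a
subalgebra containing $m+1$ inequivalent elements and the parameters that
distinguish them. Changing one parameter at a time, we find:
\begin{itemize}
\item[$(*)$] $\alpha$-twin tests with a bounded number of parameters are
both live or both not live.
\end{itemize}
The twin test of $p_1,p_2$ is an $\alpha$-twin of the twin test of
$p_1,p_1$, which is not live. Hence $\beta$ is $k$-coherent for any bounded
$k$.

\medskip\noindent\textsc{Claim 2.} $\kappa(\beta)=0$.

\medskip
Suppose $Q=(a,b)$ is nontrivial and $Q\approx(e,e)$. We may assume that
$\beta=\Cg(Q)$. The map $g(x)=d(x,b,e)$ collapses $Q$. Let $T$ be a
transversal for $\alpha$, and let $\m C=\Sg(T\cup\{b,e\})$. For each
$\alpha$-class $E$, let $G_E$ be the composite, in some order, of the tests
$d(x,y,f)$ with $f\in C\cap E$.

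We show that $G_E$ sees no pair of $\beta\cap E^2$. By Lemma~\ref{lm:conn},
used relative to $\alpha$, it suffices to consider pairs $p(Q)\in E^2$
where $p$ has at most $m^2$ parameters. Let $p_0$ be an $\alpha$-twin of
$p$ over $T$, and put $f=p_0g(b)\in C\cap E$. The pair which enters the
factor $d(x,y,f)$ of $G_E$ has the form $hp(Q)$, where $h$ is a composite
of boundedly many maps $d(x,c_1,c_2)$ with $c_1,c_2\in E$. Let $h_0$ be
obtained by replacing these parameters by $f$. Then $hp(d(x,b,b))$ and
$h_0p_0g(x)$ are $\alpha$-twins, which send $Q$ to $hp(Q)$ and $(f,f)$
respectively. By coherence $hp(Q)\approx(f,f)$. This says that the output
of the factor $d(x,y,f)$ is trivial.

For a live test $t$, let $N(t)\geq1$ be the number of $\alpha$-classes
containing a nontrivial output of $t$ on $\beta$. Choose such a class $E$
and such an output $(u,v)\in E^2$. Let $t_1$ be $t$ followed by $G_E$.
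Replacing every parameter of $G_E$ by $v$ gives a test that fixes $(u,v)$,
so $t_1$ is live by $(*)$. Now $G_E$ collapses the outputs in $E$, and
sends those in any other class into a single class. So $N(t_1)<N(t)$.
Starting from $t(x,y)=x$, we reach a contradiction in at most $m$ steps.
This proves Claim~2.

\medskip
By Lemma~\ref{lm:coh}, $\alpha$ centralizes $\beta$. We may assume that
$\beta$ is principal, say $\beta=\Cg(Q)$. By Propositions~\ref{prp:ab}(2)
and~\ref{prp:diff}(2), every pair in $\beta$ has the same difference as
$p_0(Q)$ for one of the finitely many unary polynomials $p_0$ over a fixed
transversal for $\alpha$. So the $\beta$-classes are finite. On each of the
finitely many $\sigma$-classes, a congruence below $\beta$ is the coset
relation of a subgroup of a fixed $\beta$-class. Hence there are only
finitely many congruences below $\beta$. Any minimal one will serve as
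$\mu$.
\end{proof}

\section{Congruences disjoint from a minimal abelian congruence}
\label{sec:disj}

In this section we add the following to Assumption~\ref{assum:main}.

\begin{assum}\label{assum:disj}
$\m A\in\K_n$, and $\sigma$ is an abelian congruence such that
$\m A/\sigma$ is a finite member of $\K$. The congruence $\mu\leq\sigma$ is
minimal, $\alpha=(0:\mu)$, and $\theta$ is maximal among the congruences
disjoint from $\mu$.
\end{assum}

Then $\sigma,\theta\leq\alpha$, and $\alpha$ has index at most $m$ by
Theorem~\ref{thm:cent}. The algebra $\m A/\theta$ is subdirectly
irreducible, and $\alpha/\theta$ centralizes its monolith
$(\mu\vee\theta)/\theta$ by Proposition~\ref{prp:ab}(4). Fix a transversal
$T$ for $\alpha$ and a nontrivial pair $(a_0,b_0)\in\mu$. Our aim is to
prove that $\alpha$ is abelian modulo $\theta$.

\begin{df}\leavevmode
\begin{enumerate}
\item For $\m C\leq\m A$, let $\eps_{\m C}$ be the least congruence of
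$\m C$ which contains $\theta|_C$ and modulo which $\alpha|_C$ is abelian.
\item A congruence $\zeta$ is \emph{central} if $\mu\leq\zeta\leq\alpha$
and $C(\alpha,\zeta;\theta)$.
\end{enumerate}
\end{df}

Note that $\eps_{\m C}$ increases with $\m C$. If $\zeta$ is central, then
$\zeta\vee\theta=\theta\circ\zeta\circ\theta$, and $\alpha/\theta$
centralizes $(\zeta\vee\theta)/\theta$. Thus Proposition~\ref{prp:diff}
applies in $\m A/\theta$. In particular, ``$\approx$ modulo $\theta$'' is
an equivalence relation on the pairs in $\zeta$.

\begin{lm}\label{lm:central}
Suppose $\m C\leq\m A$ is bounded and $\zeta$ is central.
\begin{enumerate}
\item $\eps_{\m C}\wedge\mu=0$.
\item $\eps_{\m C}\wedge\zeta\leq\theta$.
\item The $\zeta$-pairs in any one $\alpha$-class fall into at most $m$
classes under $\approx$ modulo $\theta$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\nu\leq\mu$ be a minimal congruence of $\m C$, and let
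$\psi\geq\theta|_C$ be maximal among the congruences of $\m C$ disjoint
from $\nu$. Since $\alpha$ centralizes $\nu$, Corollary~\ref{cor:si} gives
$\eps_{\m C}\leq\psi$. So $\eps_{\m C}$ contains no such $\nu$, which
proves (1).

Now enlarge $\m C$ to contain $T$, $a_0$ and $b_0$. We claim that if a
congruence $\psi\geq\eps_{\m C}$ of $\m C$ contains a pair
$Q\in\zeta\setminus\theta$, then it contains $(a_0,b_0)$. By
Proposition~\ref{prp:ab}(2), some polynomial $p$ of $\m A$ sends $Q$ to
$(a_0,b_0)$ modulo $\theta$. Let $p_0$ be an $\alpha$-twin of $p$ over $T$,
and put $(a,b)=p_0(Q)\in\psi$. By Proposition~\ref{prp:diff},
$d(a_0,b_0,b)\mathrel\theta d(b_0,b_0,a)$. In $\m C/\psi$, where $\alpha$
is abelian, this says that $a_0-b_0=a-b=0$. This proves the claim, and (2)
follows from (1).

For (3), let $\m C$ also contain $m+1$ given $\zeta$-pairs from one
$\alpha$-class. Choose $\psi$ as in the first paragraph, with
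$\nu\leq\Cg^{\m C}(a_0,b_0)$. Then $\psi$ has index at most $m$ and omits
$(a_0,b_0)$. Two of the given pairs, say $(a,b)$ and $(c,e)$, satisfy
$a-b=c-e$ in $\m C/\psi$. So $(d(a,b,e),d(b,b,c))$ lies in
$\psi\wedge\zeta$. By the claim it lies in $\theta$.
\end{proof}

The next lemma is our criterion for centrality. Its conclusion mentions no
bound, and this is what allows it to be applied any number of times.

\begin{lm}\label{lm:glue}
Suppose $\mu\leq\beta\leq\alpha$, and $N\geq4r$ is bounded. Assume that
every pair in $\beta$ which lies in $\eps_{\m C}$ for some $2N$-generated
$\m C$ also lies in $\eps_{\m D}$ for some $N$-generated $\m D$. Then
$\beta$ is central.
\end{lm}

\begin{proof}
Let $\delta$ be the set of pairs in $\beta$ that lie in $\eps_{\m D}$ for
some $N$-generated $\m D$. By hypothesis $\delta$ is transitive and closed
under basic translations, so it is a congruence. It contains
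$\theta\wedge\beta$, and it is disjoint from $\mu$ by
Lemma~\ref{lm:central}(1). Lemma~\ref{lm:pent}, with $\pi=\theta$, gives
$(\delta\vee\theta)\wedge\mu=0$. So $\delta\leq\theta$ by the maximality of
$\theta$.

Hence $\beta\wedge\eps_{\m D}=\beta\wedge\theta$ in each $4r$-generated
subalgebra $\m D$, and there $\alpha$ centralizes $\beta$ modulo
$\beta\wedge\theta$. Apply Lemma~\ref{lm:local} to
$\m A/(\beta\wedge\theta)$.
\end{proof}

We first show that $\sigma$ is central. Tests are now taken relative to
$\alpha$. The output of a twin test always lies in $\eps_{\m C}$, for any
$\m C$ containing the input and the parameters. This is because twins have
the same linear part modulo $\eps_{\m C}$.

Given a subalgebra $\m C$, call a test $(u,E)$ over $C$ a \emph{unit} if
\[
(u(a,b),a)\in\eps_{\Sg(C\cup\{a,b\})}\quad\text{for all }
(a,b)\in\sigma\cap E^2.
\]
The output of a unit is congruent to its input, entry by entry, modulo this
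congruence. The identity is a unit, and units on $E$ are closed under
composition.

\begin{lm}\label{lm:unit}
Suppose $\zeta,\beta\leq\sigma$ and $\beta$ is homogeneous over $\zeta$.
Suppose also that a twin test $q$ with a bounded number of parameters sees
$\beta$ modulo $\zeta$. Then there is a bounded subalgebra over which, for
each $\alpha$-class $E$, there is a unit $(u_E,E)$ that does not see
$\beta$ modulo $\zeta$.
\end{lm}

\begin{proof}
In this proof, call a test \emph{live} if it sees $\beta$ modulo $\zeta$.
Suppose a test $W$ with boundedly many parameters sees $\beta$, and $t$ is
live. Some output $Q$ of $t$ on $\beta$ is outside $\zeta$. By homogeneity
$W$ sees $\Cg(Q)$, so by Lemma~\ref{lm:conn} it sees $p(Q)$ for some $p$
with at most $m^2$ parameters. Then $W\circ p\circ t$ sees $\beta$. We say
that we have \emph{prefixed} $t$ to $W$, using the \emph{connector} $p$.

Put $M=m^2$. Start with $W=q$, and let $\m C_0$ be generated by $T$ and the
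parameters of $q$. Carry out stages $i=0,\dots,M$. Stage $i$ consists of
$M^2+1$ rounds, and in each round we prefix every live test over $C_i$.
Then we let $\m C_{i+1}$ be generated by $C_i$ and the parameters of the
connectors used in stage $i$. All these subalgebras are bounded.

The final $W$ sees some $Q\in\beta$. Let $\m C^*$ be generated by $C_{M+1}$
and $Q$. Choose a congruence $\psi\leq\alpha$ of $\m C^*$, of index at most
$M$, which omits the output of $W$ on $Q$. Then $\psi$ omits all the
intermediate pairs. Tests over $C^*$ act on pairs from $\m S=\m C^*/\psi$,
and the $\alpha$-class of such a pair is well defined.

As $|S|\leq M$, there is an $i\leq M$ such that $C_i$ and $C_{i+1}$ have
the same image in $\m S$. So the connectors of stage $i$ act on $\m S$ as
polynomials over $C_i$. Two of the rounds of stage $i$ receive the same
nontrivial pair $P\in S^2$ as input. Let $O$ be the set of pairs from
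$\m S$ that can be reached from $P$, and from which $P$ can be reached, by
tests over $C_i$. The members of $O$ are nontrivial, and they are images of
pairs in $\sigma$. A complete round lies between the two occurrences of
$P$. Therefore:
\begin{itemize}
\item[$(\dagger)$] every live test over $C_i$ sends some member of $O$ to a
member of $O$.
\end{itemize}

Fix $E$. Among the units $(u,E)$ over $C_i$, choose one for which the set
$u(O)\cap O$ is as small as possible. By $(\dagger)$, it suffices to show
that this set is empty. Suppose it contains $P_1$. Since $q$ is live, there
is a test $(g,E)$ over $C_i$ which fixes $P_1$ and is a composite having
$q$ as a factor. On any $(a,b)\in\sigma\cap E^2$, its output lies in $E^2$
and in $\eps_{\Sg(C_i\cup\{a,b\})}$. As $\alpha$ is abelian modulo that
congruence,
\[
u_1(x,y)=d(x,g(x,y),g(y,y))
\]
is a unit on $E$. If $P_1=(a,b)$, then the output of $u_1$ on $P_1$ is
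$(d(a,a,b),d(b,b,b))$, which is trivial. No pair in $u(O)\setminus O$ can
be sent into $O$ by a test over $C_i$. So the unit $u_1\circ u$ contradicts
the choice of $u$.
\end{proof}

\begin{prp}\label{prp:sigcentral}
$\sigma$ is central.
\end{prp}

\begin{proof}
Since $\mu$ is central, Zorn's Lemma gives a maximal central
$\zeta\leq\sigma$. Suppose $\zeta\neq\sigma$, and choose $\beta\leq\sigma$
homogeneous over $\zeta$. We show that $\beta_1=\beta\vee\zeta$ is central,
which is a contradiction. Note that a test which does not see $\beta$
modulo $\zeta$ does not see $\beta_1$ modulo $\zeta$ either. Consider the
twin tests of twins with at most $k_0$ parameters, where $k_0$ is as in
Lemma~\ref{lm:coh}.

\medskip\noindent\textsc{Case 1}: none of these tests sees $\beta$ modulo
$\zeta$.

Their outputs on $\beta_1$ lie in $\zeta\wedge\eps_{\m C}$ for suitable
bounded $\m C$, and hence in $\theta$ by Lemma~\ref{lm:central}(2). So the
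abelian congruence $\bar\beta=(\beta_1\vee\theta)/\theta$ of $\m A/\theta$
is $k_0$-coherent. By Lemma~\ref{lm:coh}, $\kappa(\bar\beta)$ is a
congruence. By Proposition~\ref{prp:diff} it is disjoint from the monolith,
so it is $0$. Lemma~\ref{lm:coh} now shows that $\beta_1$ is central.

\medskip\noindent\textsc{Case 2}: one of these tests sees $\beta$ modulo
$\zeta$.

Let $\m C_*$ and the units $u_E$ be given by Lemma~\ref{lm:unit}. Choose a
bounded $N\geq4r$ such that $\m C_*$ has at most $N-2$ generators. Suppose
$Q\in\beta_1\cap E^2$ lies in $\eps_{\m C}$ with $\m C$ $2N$-generated. The
output of $u_E$ on $Q$ lies in $\zeta$ and in $\eps_{\Sg(C\cup C_*)}$, so
it lies in $\theta$ by Lemma~\ref{lm:central}(2). Since $u_E$ is a unit,
$Q\in\eps_{\m D}$, where $\m D$ is generated by $C_*$ and $Q$. So $\beta_1$
is central by Lemma~\ref{lm:glue}.
\end{proof}

To climb from $\sigma$ to $\alpha$ we use the next result. The calculation
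with $w$ in its proof is of the kind used by Kearnes and Szendrei \cite{ks}
to compare the symmetric and linear commutators.

\begin{prp}\label{prp:step}
Suppose $\beta,\gamma\leq\alpha$, the index of $\gamma$ is at most $m^2$,
and $\zeta=\beta\wedge\gamma$ is central. Then $\beta$ is central.
\end{prp}

\begin{proof}
By Lemma~\ref{lm:central}(3), there is a set $Y$ of at most $m^2$ pairs
which represent all pairs in $\zeta$ under $\approx$ modulo $\theta$.
Choose a set $Z$ of at most $m^4$ pairs in $\beta$ which represent all
pairs in $\beta$ entry by entry modulo $\gamma$. Let $\m C_0$ be generated
by the entries of the pairs in $Y\cup Z$.

\medskip\noindent\textsc{Claim.} For each $(u,v)\in\beta$ there are
$u_0,v_0\in C_0$ in the $\alpha$-class of $v$ such that $u-v=u_0-v_0$ in
$\m C/\eps_{\m C}$, where $\m C=\Sg(C_0\cup\{u,v\})$.

\medskip
Choose $(u_1,v_1)\in Z$ with $u\mathrel\gamma u_1$ and
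$v\mathrel\gamma v_1$. Calculate in the group carried by the $\alpha$-class
of $v$ in $\m C/\eps_{\m C}$, with $v_1$ as zero. The elements of $C_0$ in
this class are closed under $d$, so they give a subgroup $H$. We must show
that $u-v\in H$. Put
\[
x=w(u,v_1,v_1,\dots,v_1),\qquad y=w(v,u_1,v_1,\dots,v_1).
\]
Then $x\mathrel\beta y$. By the WNU identities we also have
$x\mathrel\gamma y$. So $(x,y)\in\zeta$, and $x-y\in H$ by the choice of
$Y$.

On this group, $w$ has the form $\rho(x_1+\dots+x_l)$ for an endomorphism
$\rho$ with $l\rho=1$. Hence $u-v-u_1=l(x-y)\in H$. As $u_1\in H$, the
Claim follows.

\medskip
The set $\eps_{\m C}\cap C_0^2$ increases with $\m C\geq\m C_0$, and it can
increase at most $|C_0|^2$ times. So there are a bounded $N\geq4r$ and a
subalgebra $\m C_1\geq\m C_0$ with at most $N-2$ generators such that
\[
\eps_{\m C}\cap C_0^2=\eps_{\m C_1}\cap C_0^2
\quad\text{for every $3N$-generated }\m C\geq\m C_1.
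\]
Suppose $(u,v)\in\beta\cap\eps_{\m C}$ with $\m C$ $2N$-generated, and take
$u_0,v_0$ from the Claim. Then $(u_0,v_0)\in\eps_{\Sg(C\cup C_1)}$, so
$(u_0,v_0)\in\eps_{\m C_1}$. By the Claim again,
$(u,v)\in\eps_{\Sg(C_1\cup\{u,v\})}$. Now apply Lemma~\ref{lm:glue}.
\end{proof}

\begin{thm}\label{thm:disj}
Given Assumption~\ref{assum:disj}, $\theta$ is a $\K$-congruence.
\end{thm}

\begin{proof}
Since $\m A/\sigma$ is a finite member of $\K$, we can write
$\sigma=\psi_1\wedge\dots\wedge\psi_l$ with each $\psi_j$ of index at most
$m$. Put $\beta_j=\alpha\wedge\psi_1\wedge\dots\wedge\psi_j$. Then
$\beta_l=\sigma$ is central by Proposition~\ref{prp:sigcentral}. As
$\beta_j=\beta_{j-1}\wedge(\alpha\wedge\psi_j)$, Proposition~\ref{prp:step}
and downward induction show that $\beta_0=\alpha$ is central.

For $x,y,e$ in one $\alpha$-class, $(x,e)\approx(y,e)$ holds modulo
$\theta$ exactly when $x\mathrel\theta y$. So by Lemma~\ref{lm:central}(3),
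$\theta$ has index at most $m^2$. Lemma~\ref{lm:wep}(2) gives
$(a_0,b_0)\notin\theta'$. Hence $\theta'\wedge\mu=0$, and $\theta'=\theta$
by maximality.
\end{proof}

\section{Finite bases and algorithms}\label{sec:basis}

We have assumed the WEP only for small algebras. This is why one argument
yields both parts of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:eff}
Suppose $\F$ and $\K$ are as in Theorem~\ref{thm:main}, and put
$n=n_0+m^2$. If every member of $\K$ with at most $|F_\K(n)|$ elements has
the WEP, then:
\begin{enumerate}
\item $\K=\K_n$;
\item $\K$ has the WEP.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $\K$ is nontrivial. Then Assumption~\ref{assum:main}
holds for every value of the parameter from $n_0$ to $n$.

(1) It suffices to show that each finitely generated $\m A\in\K_n$ lies in
$\K$. Form the algebras $\m A_0,\dots,\m A_j$ of
Proposition~\ref{prp:series}, where $j\leq m$ and $\sigma(\m A_j)=0$. They
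are finitely generated, and they lie in $\K_{n_0}$ by
Proposition~\ref{prp:sigma}. By Proposition~\ref{prp:nonab}, the
$\K$-congruences of $\m A_j$ separate points. So $\m A_j\in\K$.

Suppose $\m A_{i+1}\in\K$; it is finite because $\K$ is locally finite. Put
$\sigma=\sigma(\m A_i)$, and let $Q$ be a nontrivial pair from $\m A_i$. If
$Q\notin\sigma$, then $\sigma$ is a $\K$-congruence omitting $Q$. If
$Q\in\sigma$, then $\Cg(Q)$ contains a minimal congruence $\mu$ by
Theorem~\ref{thm:cent}. A maximal congruence disjoint from $\mu$ omits $Q$,
and it is a $\K$-congruence by Theorem~\ref{thm:disj}. So $\m A_i\in\K$,
and by downward induction $\m A\in\K$.

(2) Quasi-identities are finitary and $\K$ is locally finite, so a failure
of the WEP would occur in a finite $\m B\in\K$. It suffices to show that
$\theta\wedge\beta=0$ implies $\theta'\wedge\beta=0$, since this can be
applied twice. Suppose instead that $\theta'\wedge\beta$ contains a minimal
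congruence $\mu$. By the proof of (1), $\m B/\sigma(\m B)\in\K$. Apply
Theorem~\ref{thm:disj} if $\mu\leq\sigma(\m B)$, and
Proposition~\ref{prp:nonab} otherwise. In both cases $\theta$ lies in a
$\K$-congruence that does not contain $\mu$. This contradicts
$\mu\leq\theta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The number $n$ and the finite algebra $\m F=\m F_\K(n)$ can be computed
from $\F$. The operation tables of $\m F$ give finitely many identities in
$n$ variables which force every $n$-generated algebra to be a quotient of
$\m F$. For each congruence $\theta$ of $\m F$ and each pair in $\theta'$,
add the quasi-identity saying that the equations in $\theta$ imply the
equation given by that pair. The resulting finite set axiomatizes $\K_n$.
So (1) follows from Theorem~\ref{thm:eff}(1).

For (2), list the members of $\K$ with at most $|F|$ elements and check the
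WEP in each. By Theorem~\ref{thm:eff}(2), $\K$ has the WEP if and only if
all of them pass.
\end{proof}

\begin{cor}
For $\F$ and $\K$ as in Theorem~\ref{thm:main}, each of the following is
decidable:
\begin{enumerate}
\item whether $\K$ is a variety;
\item given $k$, whether every subdirectly irreducible algebra in the
variety generated by $\F$ has at most $k$ elements;
\item whether $\K$ is relatively congruence modular.
\end{enumerate}
\end{cor}

\begin{proof}
(1) A variety has the WEP, so test for that first. If it holds, then
$\K=\K_n$. In that case $\K$ is a variety if and only if every quotient of
$\m F_\K(n)$ lies in $\K$.

(2) List the subdirectly irreducible members of the variety that have at
most $k$ elements. Use (1) to test whether they generate a quasivariety
which is a variety and contains $\F$.

(3) By Kearnes and McKenzie \cite[Theorem 4.1 and p.~482]{km} (see also
\cite[\S4]{kearnes}), $\K$ is relatively modular if and only if it has the
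WEP and satisfies the relative shifting lemma. By the usual argument with
free algebras, the latter is equivalent to the following finite condition.
In $\m F_\K(x,y,z,u)$, the pair $(x,u)$ lies in
$((\alpha\wedge\beta)\vee\Cg(y,z))'$, where $\alpha=\Cg((x,u),(y,z))$ and
$\beta=\Cg((x,y),(z,u))$.
\end{proof}

\section{Conclusion and questions}

For finitely generated quasivarieties with a Taylor term, we have shown
that the WEP is determined by the members of a computable size, and that it
guarantees a finite basis. The Taylor term was used throughout, so our
theorem does not replace the results of \cite{pigozzi,dmmn} for
quasivarieties that lack one.

Mar\'oti and McKenzie \cite{mm} proved, without the WEP, that a finitely
generated quasivariety with meet-semidistributive congruence lattices lies
in a finitely based, finitely generated quasivariety. Lemma~\ref{lm:rad}
suggests a hypothesis under which this might extend to Taylor algebras.

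\begin{prb}
Suppose $\K$ is finitely generated and has a Taylor term. Suppose that, in
each finite member, the intersection of the centralizers of the minimal
congruences is abelian. Is $\K$ contained in a finitely based, finitely
generated quasivariety?
\end{prb}

Our value of $n$ comes from iterating the free spectrum of $\K$ many times,
so our algorithm is of no practical use.

\begin{prb}
Can the WEP be decided in elementary time for finitely generated
quasivarieties with a Taylor term?
\end{prb}

\section*{Appendix: An example}

We describe a quasivariety which satisfies the hypotheses of
Theorem~\ref{thm:main}(1) and generates a residually large variety.

Let $\m S$ be the group $Q_8\times\mathbb Z_2$ with one further operation
$e$. The value $e(x,y,u,v)$ is the generator of the factor $\mathbb Z_2$ if
$x\neq y$ and $u\neq v$, and is the identity element otherwise. Let $\K^1$
be the quasivariety generated by $\m S$; it has a Maltsev term.

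Given $\m B\leq\m S^I$, define the \emph{support} of a congruence to be the
set of coordinates at which some pair in it differs. If $(a,b)\in\alpha$
and $(c,f)\in\beta$ differ at a common coordinate, then $(e(a,b,c,f),1)$ is
a nontrivial pair in $\alpha\wedge\beta$. So disjoint congruences have
disjoint supports. The pairs that agree outside a given set of coordinates
form a $\K^1$-congruence, so $\alpha'$ has the same support as $\alpha$.
Hence $\K^1$ has the WEP. On the other hand, $\m S$ has a quotient which is
$Q_8$ with $e$ constant. Central products of copies of $Q_8$ then give
arbitrarily large subdirectly irreducible algebras in the variety generated
by $\m S$.

Let $\K^2$ be the variety generated by the multiplicative semigroup
$\{0,1,-1\}$. Its members are semilattices of groups of exponent at most
$2$, and its subdirectly irreducible members embed in the generator. So it
is finitely generated as a quasivariety. It has the WNU $xyz$. It contains
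all semilattices and all groups of exponent $2$, so it is neither
congruence modular nor congruence meet-semidistributive.

Let $\K$ be the non-indexed product of $\K^1$ and $\K^2$. Its members are
the products $\m B_1\times\m B_2$ with $\m B_i\in\K^i$, and their
congruences are product congruences. So $\K$ is finitely generated, has
finite signature, and has a Taylor term and the WEP. It is neither
relatively modular nor relatively meet-semidistributive, and it lies in no
variety with a finite residual bound.

\end{document}
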